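\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gain}{\operatorname{Gain}}
\newcommand{\Loss}{\operatorname{Loss}}

\begin{document}
\title[Neumann zeta function]{The disk minimizes the Neumann zeta function among simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among simply connected planar domains of given area, the disk uniquely minimizes the spectral zeta function of the Neumann Laplacian, for every exponent $s>1$. When $s\geq 2$ the domains may have any number of holes. This answers a question of Freitas and Laugesen in those cases, and carries the inequalities of Szeg\H{o} and Weinberger over to the full spectrum.
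\end{abstract}
\maketitle

\section{\bf Introduction and results}

Does the free circular membrane remain extremal when all of its frequencies are taken into account? Write
\[
0=\mu_1<\mu_2\leq\mu_3\leq\cdots\to\infty
\]
for the Neumann eigenvalues of a bounded Lipschitz domain $\Omega\subset\R^n$. At fixed volume the ball maximizes $\mu_2$, by Szeg\H{o} \cite{S54} and Weinberger \cite{W56}, but it loses to a pair of balls already for $\mu_3$ \cite{GNP09,BH19}. Thus one must look at the eigenvalues collectively. Freitas and Laugesen \cite[Section 1.3]{FL} recorded as an open problem whether the ball minimizes the spectral zeta function
\[
\zeta_\Omega(s)=\sum_{j=2}^\infty \mu_j(\Omega)^{-s},\qquad s>n/2 .
\]

\subsection{Simply connected domains} We solve the problem in the setting of Szeg\H{o}'s theorem, on the whole range of convergence.

\begin{thmx}[Neumann zeta function is minimal for the disk]\label{th:A}
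Let $\Omega\subset\R^2$ be a bounded, simply connected Lipschitz domain, and $B$ a disk of the same area. Then
\[
\zeta_\Omega(s)\geq\zeta_B(s),\qquad s>1 .
\]
For each $s$, equality holds only when $\Omega$ is a disk.
\end{thmx}

The obstacle is orthogonality to the constant. When the eigenfunctions of the disk are transplanted conformally to $\Omega$, the isoperimetric inequality pushes mass toward the boundary, which produces a gain. But the transplanted functions acquire nonzero means, and subtracting these produces a loss. Szeg\H{o} had two means to deal with, and removed them by a M\"obius transformation. Here there are infinitely many.

We control them with two further consequences of Szeg\H{o}'s normalization. First, the means cause the two lowest modes to interact with the higher ones, and this interaction raises the zeta function (Lemmas \ref{le:factor} and \ref{le:schur}). Second, the normalization makes two vectors in the Bergman space orthogonal, so that consecutive moments can be estimated in pairs for the price of one (Lemma \ref{le:pair}).

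\subsection{Multiply connected domains} For larger exponents the first mechanism suffices, and the topological hypothesis can be dropped.

\begin{thmx}[Domains with holes]\label{th:B}
Let $\Omega\subset\R^2$ be any bounded Lipschitz domain, and $B$ a disk of the same area. Then
\[
\zeta_\Omega(s)\geq\zeta_B(s),\qquad s\geq2 .
\]
For each $s$, equality holds only when $\Omega$ is a disk.
\end{thmx}

Taking $s$-th roots and letting $s\to\infty$ recovers Weinberger's inequality in the plane. We prove Theorem \ref{th:B} first, after which Theorem \ref{th:A} needs proving only for $1<s<2$.

\subsubsection*{Remarks on the literature}
The strongest earlier result of this kind under a volume constraint, to our knowledge, is that of He, Li and Tang \cite{HLT}. They proved the Ashbaugh--Benguria conjecture that the ball minimizes $1/\mu_2+\dots+1/\mu_{n+1}$. That sum involves only the lowest positive eigenvalue of the ball.

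Inequalities for the whole spectrum are known when the conformal radius is fixed instead of the area. P\'olya and Schiffer \cite{PS54} treated reciprocal sums of Dirichlet eigenvalues, Laugesen and Morpurgo \cite{LM98} the Dirichlet zeta function, and Dittmar \cite{D02} reciprocal sums of Neumann eigenvalues. A domain of conformal radius $R$ has area at least $\pi R^2$, and so Theorem \ref{th:A} is stronger than the zeta inequality under that normalization. Tang and Wang \cite{TW} recently proved P\'olya's conjecture for simply connected free membranes. It bounds $\zeta_\Omega(s)$ below by $\sum_{j\geq1}(|\Omega|/4\pi j)^s$, a value that no such domain attains. For analogous questions on the Steklov spectrum, see \cite{HPS,JS}.

Our use of conformal transplantation and a center of mass follows Szeg\H{o}. Reducing a spectral sum to the radial monotonicity of a kernel on the diagonal is the approach of Laugesen and Morpurgo, whose monotonicity conjecture for the Neumann heat kernel was proved by Pascu and Gageonea \cite{PG11}. The factor of two gained in Lemma \ref{le:pair} resembles the improved Lebedev--Milin inequality for centered measures \cite{OPS}.

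\subsection{Future directions} The problem remains open for multiply connected domains when $1<s<2$, and we do not address higher dimensions or hyperbolic space. One would also like to know whether the disk minimizes every partial sum $\sum_{j=2}^N1/\mu_j$ at fixed area.

\section{\bf Conformal transplantation}

Rescale so that $|\Omega|=\pi$. Write $z=re^{i\theta}$ for points in the unit disk $\D$, and $m$ for area measure on $\D$ divided by $\pi$.

\begin{lemma}[Centering]\label{le:center}
Let $U(z)=u(r)e^{i\theta}$, where $u\in C[0,1]$ and $u(0)=0<u(1)$. There is an injective holomorphic map $f:\Omega\to\D$, surjective if $\Omega$ is simply connected, such that the pushforward $\rho$ of $dx/\pi$ under $f$ satisfies
\begin{equation}\label{eq:center}
\int U\,d\rho=0,\qquad A(r):=\rho(\{|z|<r\})\leq r^2\quad(0<r<1).
\end{equation}
\end{lemma}

\begin{proof}
We use the classical circular slit maps \cite[Chapter VII]{N52}. By Koebe's theorem, $\Omega$ may be identified conformally with $\D\setminus\bigcup K_i$, where the $K_i\subset\D$ are finitely many disjoint closed disks (possibly none) and the outer boundaries correspond.

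For $y\in\overline\D$ let $M_y(z)=(z-y)/(1-\bar yz)$. Let $h_y$ be the holomorphic function on $\D\setminus\bigcup K_i$ such that $\operatorname{Re}h_y+\log|M_y|$ is constant on each $\partial K_i$, while on $\partial\D$ the real part of $h_y$ vanishes and the imaginary part has mean zero. It is obtained by solving a Dirichlet problem and adding harmonic measures to cancel the periods. The data $\log|M_y|$ depend continuously on $y$ in $L^2(\partial K_i)$ and vanish when $|y|=1$. Hence $f_y=M_ye^{h_y}$ depends continuously on $y\in\overline\D$, locally uniformly, and $f_y\equiv-y$ when $|y|=1$.

Suppose $y\in\D\setminus\bigcup\partial K_i$. Then $|f_y|$ equals $1$ on $\partial\D$ and a constant $r_i$ on $\partial K_i$. By the argument principle, a value $w$ with $|w|\neq1,r_i$ is taken $1_{\{|w|<1\}}$ times if $y$ lies in no $K_i$, and $1_{\{|w|<1\}}-1_{\{|w|<r_i\}}$ times if $y\in K_i$. Since $f_y$ is open, it is an injection into $\D$.

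Regard $f_y$ as a map on $\Omega$. If $r\neq r_i$ and $A(r)>0$, then $\{|f_y|=r\}$ is a Jordan curve in $\Omega$ enclosing $\{|f_y|<r\}$. Its length $\ell$ satisfies
\[
4\pi^2A(r)\leq\ell^2\leq2\pi^2rA'(r)
\]
by the isoperimetric and Cauchy--Schwarz inequalities. Thus $A(r)/r^2$ is increasing, and so $A(r)\leq r^2$. Injectivity and this bound persist for $y\in\partial K_i$, by Hurwitz's theorem and Fatou's lemma. (The map is nonconstant because it has winding number $1$ on $\partial\D$.)

Finally, the continuous field $y\mapsto\int_\Omega U(f_y)\,dx$ equals $-\pi u(1)y$ on the unit circle, and so it vanishes at some $y\in\D$.
\end{proof}

Let $\HH$ be the complex space $H^1(\D)$ modulo constants, with inner product $\langle v,w\rangle=\int\nabla v\cdot\nabla\bar w\,dm$ and norm $\|\cdot\|$. Define the covariance operator $G\geq0$ on $\HH$ by
\[
\langle Gv,w\rangle=\int v\bar w\,d\rho-\int v\,d\rho\int\bar w\,d\rho .
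\]
The map $v\mapsto v\circ f$ does not increase the Dirichlet integral. By the minimax principle, the $k$-th largest eigenvalue of $G$ is therefore at most $1/\mu_{k+1}(\Omega)$. In particular $G$ is Hilbert--Schmidt, and
\begin{equation}\label{eq:trace}
\zeta_\Omega(s)\geq\tr G^s .
\end{equation}

Write $G_0$ for the same operator with $m$ in place of $\rho$. Let $u_j$, $j\geq2$, be the nonconstant Neumann eigenfunctions of $\D$, orthonormal in $L^2(m)$, with eigenvalues $\lambda_j=\mu_j(\D)$. Then $e_j=u_j/\sqrt{\lambda_j}$ is an orthonormal basis of $\HH$, with $G_0e_j=e_j/\lambda_j$. Putting $\sigma=\rho-m$, we have
\begin{equation}\label{eq:diag}
\langle(G-G_0)e_j,e_j\rangle=\frac1{\lambda_j}\Big(\int|u_j|^2\,d\sigma-\Big|\int u_j\,d\sigma\Big|^2\Big).
\end{equation}
These two terms are the gain and the loss described in the Introduction.

\section{\bf A factorization lemma for the first excited state}

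Write $\lambda=\lambda_2=3.3899\ldots$, and take $u_2=U=u(r)e^{i\theta}$ and $u_3=\overline U$, where $u$ is a positive multiple of $J_1(\sqrt\lambda\,r)$.

\begin{lemma}[Factorization]\label{le:factor}
If $\psi$ is a real-valued finite linear combination of $u_4,u_5,\dots$, then $\psi-\psi(0)=\operatorname{Re}(U\chi)$ for a smooth function $\chi$ with
\[
\|\chi\|^2\leq\frac{0.96}{\lambda}\int|\Delta\psi|^2\,dm .
\]
\end{lemma}

\begin{proof}
Write $\psi-\psi(0)=\psi_0+2\operatorname{Re}\sum_{q\geq1}\psi_q$, where $\psi_q=g(r)e^{iq\theta}$ and $g$ depends on $q$. Take $\chi=(\psi_0+2\sum_{q\geq1}\psi_q)/U$, which is smooth. For fixed $q$, put
\[
E=\int_0^1|\nabla(\psi_q/U)|^2r\,dr,\quad D_1=\int_0^1|\nabla\psi_q|^2r\,dr,\quad D_2=\int_0^1|\Delta\psi_q|^2r\,dr .
\]
Let $\eta=r^2/u^2$. Since $\eta(0)<0.96/\lambda$ by Lemma \ref{le:J}, orthogonality of the angular modes reduces the task to showing
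\begin{equation}\label{eq:goal}
E\leq\eta(0)D_2\quad(q=0),\qquad E\leq\tfrac12\eta(0)D_2\quad(q\geq1).
\end{equation}
We may assume $g$ is real.

Let $w=g/r$. Integrating by parts, with $(ru')'=(r^{-2}-\lambda)ru$ and $u'(1)=0$, gives
\[
E=\int_0^1\frac{\eta}{r^2}\Big(g'^2+\big[(q-1)^2+1-\lambda r^2-2(ru'/u)^2\big]\frac{g^2}{r^2}\Big)r\,dr+\eta(0)w(0)^2 .
\]
By Lemma \ref{le:J}, the square bracket is at most $q(q-2)$, and $0\leq\eta-\eta(0)\leq1.51\,\eta(0)r^2$. Hence
\begin{align}
\frac{E}{\eta(0)}&\leq\int_0^1\Big(g'^2+q(q-2)\frac{g^2}{r^2}\Big)\frac{dr}{r}+w(0)^2+1.51D_1\label{eq:E1}\\
&=\int_0^1\Big(w'^2+(q-1)^2\frac{w^2}{r^2}\Big)r\,dr+g(1)^2+1.51D_1 .\label{eq:E2}
\end{align}
Because $\psi_q$ satisfies the Neumann condition on a convex domain, the $L^2$ norm of its Laplacian dominates that of its Hessian:
\begin{equation}\label{eq:hess}
D_2\geq\int_0^1\Big(g''^2+2q^2w'^2+\big(w'-(q^2-1)w/r\big)^2\Big)r\,dr .
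\end{equation}

When $q=0$, the last term in \eqref{eq:hess} contributes $\int g'^2\,dr/r$. Also $\int g''^2r\,dr\geq j_{0,1}^2D_1\geq5D_1$, since $g'(1)=0$. As $w(0)=0$, inequality \eqref{eq:E1} yields \eqref{eq:goal}.

When $q\geq1$ we have $q\,g(1)^2=\int2qgg'\,dr\leq D_1$. If $q=1$, the integrand in \eqref{eq:hess} is at least $3w'^2r$, and $D_2\geq28D_1$ because $U$ is excluded and $(j_{1,2}')^2>28$. So \eqref{eq:E2} is at most $(1/3+2.51/28)D_2\leq D_2/2$. If $q\geq2$, then
\[
2q^2w'^2+\big(w'-(q^2-1)w/r\big)^2\geq(2q^2-1)w'^2+\tfrac12(q^2-1)^2\frac{w^2}{r^2}\geq\frac92\Big(w'^2+(q-1)^2\frac{w^2}{r^2}\Big),
\]
and $D_2\geq9D_1$ because $(j'_{2,1})^2>9$. So \eqref{eq:E2} is at most $(2/9+2.01/9)D_2\leq D_2/2$.
\end{proof}

\section{\bf Proof of Theorem \ref{th:B} --- exponents $s\geq2$}

Apply Lemma \ref{le:center} with the eigenfunction $U$. Jensen's inequality gives $\tr G^s\geq\sum_j\|Ge_j\|^s$, and convexity of $x^{s/2}$ gives
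\[
\|Ge_j\|^s\geq\lambda_j^{-s}+s\lambda_j^{1-s}\langle(G-G_0)e_j,e_j\rangle+\frac s2\lambda_j^{2-s}\|(G-G_0)e_j\|^2 .
\]
We keep the last term only for $j=2,3$. Since $U$ has mean zero for both $\rho$ and $m$,
\[
\|(G-G_0)e_2\|=\|(G-G_0)e_3\|=\frac{N}{\sqrt\lambda},\qquad N:=\sup_{\|\chi\|=1}\Big|\int U\chi\,d\sigma\Big| .
\]
Thus \eqref{eq:trace} and \eqref{eq:diag} imply
\[
\frac{\zeta_\Omega(s)-\zeta_\D(s)}{s}\geq\int\sum_{j\geq2}\frac{|u_j|^2}{\lambda_j^s}\,d\sigma+\lambda^{2-s}\Big(\frac{N^2}{\lambda}-\sum_{j\geq4}\frac1{\lambda_j^2}\Big|\int u_j\,d\sigma\Big|^2\Big).
\]

Pascu and Gageonea \cite{PG11} proved that the diagonal of the Neumann heat kernel of the disk is radially increasing at each time $\tau>0$. Multiplying $\sum e^{-\tau\lambda_j}|u_j|^2$ by $\tau^{s-1}$ and integrating shows that the bounded function $\sum\lambda_j^{-s}|u_j|^2$ is radially increasing. Its integral against $\sigma$ is therefore nonnegative, by \eqref{eq:center}.

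The last sum equals the supremum of $(\int\psi\,d\sigma)^2/\int|\Delta\psi|^2\,dm$ over the functions $\psi$ in Lemma \ref{le:factor}. Since $\int\psi\,d\sigma=\operatorname{Re}\int U\chi\,d\sigma$, this supremum is at most $0.96N^2/\lambda$. Hence
\[
\zeta_\Omega(s)-\zeta_\D(s)\geq0.04\,s\lambda^{1-s}N^2\geq0 .
\]

If equality holds then $U\sigma=0$, and so $\rho=m$. Then $|f'|\equiv1$, and $\Omega$ is congruent to a subset of $\D$ of full measure. A Lipschitz domain is the interior of its closure, and so $\Omega$ is a disk. \qed

\section{\bf Proof of Theorem \ref{th:A} --- interaction with the lowest modes}

From now on $\Omega$ is simply connected and $s=1+\e$ with $0<\e<1$. Apply Lemma \ref{le:center} with $U(z)=z$. The moments
\[
c_q=\int z^q\,d\rho
\]
then satisfy $c_1=0$.

For a self-adjoint Hilbert--Schmidt operator $X>-1$, let
\[
\Phi(X)=\tr\big(X-\log(1+X)\big)=-\log{\det}_2(1+X)\geq0 .
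\]
Put
\[
\omega_t(\mu)=\frac{t}{t+\mu},\qquad d\nu(t)=\frac{\sin\pi\e}{\pi}\,t^{-1-\e}\,dt\quad(t>0).
\]
Then
\begin{equation}\label{eq:mellin}
\int\omega_t(\mu)\,d\nu=\mu^{-\e},\qquad\int\frac{t\,d\nu}{(t+\mu)^2}=\e\mu^{-1-\e},\qquad\int\frac{\Phi(tG)}{t}\,d\nu=\frac{\tr G^s}{s} .
\end{equation}
The second formula follows from the first by differentiation, and the third by integration with respect to $1/\mu$. Define
\[
S_t=\sum_{j\geq2}\frac{\omega_t(\lambda_j)}{\lambda_j}|u_j|^2,\qquad\Gain(t)=\int S_t\,d\sigma,\qquad\Loss(t)=\sum_{j\geq2}\frac{\omega_t(\lambda_j)}{\lambda_j}\Big|\int u_j\,d\sigma\Big|^2 .
\]

\begin{lemma}[Interaction]\label{le:schur}
For $t>0$,
\[
\frac{\Phi(tG)-\Phi(tG_0)}{t}\geq\Gain(t)-\Loss(t)+\frac{t|c_2|^2}{(t+2)^2}+\sum_{q\geq3}\big(\omega_t(2)-\omega_t(2q^2)\big)\frac{|c_q|^2}{q}.
\]
\end{lemma}

\begin{proof}
Write $1+tG=(1+tG_0)(1+X)$. The product rule for $\det_2$ \cite[Chapter 9]{S05} and formula \eqref{eq:diag} give
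\[
\Phi(tG)-\Phi(tG_0)=t\tr(G_0X)+\Phi(X)=t\big(\Gain(t)-\Loss(t)\big)+\Phi(X).
\]
Here $X$ is self-adjoint for the inner product $a_0(v,w)=\langle(1+tG_0)v,w\rangle$, with respect to which $1+X$ represents the form $a(v,w)=\langle(1+tG)v,w\rangle$.

Split $X$ into blocks according to $V=\operatorname{span}\{z,\bar z\}$ and its $a_0$-orthogonal complement. Schur's determinant formula says
\[
\Phi(X)=\Phi(X_{11})+\Phi(X_{22}-R)+\tr R,\qquad R=X_{21}(1+X_{11})^{-1}X_{12}\geq0 .
\]
We discard the middle term.

Note that $a(z,z)=a(\bar z,\bar z)\leq2+t$ and $a(z,\bar z)=tc_2$. The eigenvalues of $1+X_{11}$ thus have the form $\alpha(1\pm y)$, with $\alpha>0$ and $y\geq t|c_2|/(t+2)$. Hence
\[
\Phi(X_{11})=2(\alpha-1-\log\alpha)-\log(1-y^2)\geq\frac{t^2|c_2|^2}{(t+2)^2}.
\]

The functions $z^{q-1},\bar z^{q-1}$ with $q\geq3$ are $a_0$-orthogonal to $V$ and to one another. For $h=z^{q-1}$ we have $a_0(h,h)=2(q-1)+t/q\leq(t+2q^2)/q$. Also, since $c_1=0$,
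\[
a_0(Rh,h)=\max_{v\in V\setminus\{0\}}\frac{|a(h,v)|^2}{a(v,v)}\geq\frac{|a(h,\bar z)|^2}{t+2}=\frac{t^2|c_q|^2}{t+2}.
\]
The same bounds hold for $\bar h$. Therefore
\[
\frac{\tr R}{t}\geq\sum_{q\geq3}\omega_t(2)\big(1-\omega_t(2q^2)\big)\frac{|c_q|^2}{q},
\]
and the lemma follows because $\omega_t(2)\leq1$.
\end{proof}

\section{\bf Proof of Theorem \ref{th:A}, continued --- the gain and the loss}

The measure is $d\rho=|\varphi|^2dm$, where $\varphi=(f^{-1})'$ is a unit vector in the Bergman space of holomorphic functions in $L^2(m)$. Expand $\varphi$ in the orthonormal basis $b_n=\sqrt{n+1}\,z^n$, and let $p_n$ be the squared modulus of the $n$-th coefficient. Then $\sum p_n=1$ and $A(r)=\sum p_nr^{2n+2}$. All the estimates below are linear in the $p_n$. They involve the numbers
\[
\gamma_n(k)=\int_0^1x^{k-1}(1-x^n)\,dx=\frac{n}{k(n+k)} .
\]
For example, $\int r^2\,d\sigma=\sum p_n\gamma_n(2)$.

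\begin{lemma}[Pairing of moments]\label{le:pair}
For $q\geq1$,
\[
|c_q|^2+|c_{q+1}|^2\leq\sum_np_n\Big(1-\frac{q}{n+1}\Big)_{\!+}.
\]
\end{lemma}

\begin{proof}
Let $T$ be multiplication by $z$ on the Bergman space. The moments $c_q$ and $c_{q+1}$ are the inner products of $\varphi$ and $T\varphi$, respectively, with $T^{*q}\varphi$. The vectors $\varphi$ and $T\varphi$ have norm at most $1$, and they are orthogonal because $c_1=0$. By Bessel's inequality, $|c_q|^2+|c_{q+1}|^2\leq\int|T^{*q}\varphi|^2dm$. Now use that $T^{*q}b_n=(1-q/(n+1))_+^{1/2}\,b_{n-q}$.
\end{proof}

\begin{lemma}[Loss]\label{le:loss}
For $t>0$,
\[
\Loss(t)\leq\frac{\omega_t(8)}{2}\sum_np_n\gamma_n(2)+\sum_{q\geq2}\omega_t(2q^2)\frac{|c_q|^2}{q}.
\]
\end{lemma}

\begin{proof}
The functional $v\mapsto\int v\,d\sigma$ is bounded on $\HH$, since $G$ is bounded and $\rho$ is comparable to $m$ near the origin. Represent it by $\psi\in\HH$. Then
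\[
\Loss(t)=\langle tG_0(1+tG_0)^{-1}\psi,\psi\rangle .
\]

The space $\HH$ is the orthogonal sum of $H_0^1(\D)$ and the lines spanned by $z^q$ and $\bar z^q$, $q\geq1$. As $\|z^q\|^2=2q$, the component of $\psi$ in $\operatorname{span}\{z^q,\bar z^q\}$ has squared norm $|c_q|^2/q$. Its component in $H_0^1$ is $\tau-\tau_0$, where $\tau\circ f$ is the torsion function of $\Omega$ and $\tau_0=(1-r^2)/4$. Saint-Venant's inequality \cite{P48} states that the disk maximizes torsional rigidity at given area, that is, $\int\tau\,d\rho\leq1/8$. Hence
\[
\|\tau-\tau_0\|^2=\int\tau\,d\rho-2\int\tau_0\,d\rho+\frac18\leq\frac12\int r^2\,d\sigma=\frac12\sum_np_n\gamma_n(2).
\]

Let $M$ be the operator equal to $1/8$ on $H_0^1$, to $1$ on $z,\bar z$, and to $1/(2q^2)$ on $z^q,\bar z^q$ for $q\geq2$. We claim $G_0\leq M$. The lemma then follows, because $x\mapsto tx/(1+tx)$ is operator monotone and $c_1=0$.

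The claim can be checked one angular frequency at a time. On radial functions, $G_0\leq1/j_{1,1}^2<1/8$. At frequency $\pm q$, write $v=w+h$ with $w\in H_0^1$ and $h$ harmonic. Then
\[
\int|w|^2dm\leq\frac{\|w\|^2}{j_{q,1}^2},\qquad\int|h|^2dm=\frac{\|h\|^2}{2q(q+1)},
\]
and $j_{q,1}^2>4(q+1)\sqrt{q+2}$ by Rayleigh's bound \cite[\S15.51]{W44}. To conclude, use $|v|^2\leq(q+1)|w|^2+\frac{q+1}{q}|h|^2$ when $q\geq2$, and $|v|^2\leq\frac43|w|^2+4|h|^2$ when $q=1$.
\end{proof}

\begin{lemma}[Gain]\label{le:gain}
\[
\int\Gain(t)\,d\nu\geq\sum_np_n\Big(16^{-\e}\gamma_n(2)+\frac12\sum_{k\geq3}(2k+2)^{-2\e}\gamma_n(k)\Big).
\]
\end{lemma}

\begin{proof}
Put $\kappa=\sqrt t$ and $\delta_q(x)=xI_{q+1}(x)/I_q(x)$. The properties of $\delta_q$ that we use are collected in Lemma \ref{le:I}.

\smallskip\emph{Step 1 --- Differentiating the kernel.} With respect to $m$, the Neumann function of the disk and the kernel of $(-\Delta+t)^{-1}$ are
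\begin{gather*}
-\tfrac12\log|z-z'|-\tfrac12\log|1-z\bar z'|+\tfrac14(r^2+r'^2)+\text{const.},\\
\tfrac12K_0(\kappa|z-z'|)+\tfrac12\sum_{q\in\mathbb Z}\alpha_qI_q(\kappa r)I_q(\kappa r')e^{iq(\theta-\theta')},
\end{gather*}
where $\alpha_q=-K_q'(\kappa)/I_q'(\kappa)$. Since $\omega_t(\lambda_j)/\lambda_j=1/\lambda_j-1/(\lambda_j+t)$, subtracting on the diagonal gives
\[
S_t(r)=\text{const.}-\tfrac12\log(1-r^2)+\tfrac12r^2-\tfrac12\sum_{q\in\mathbb Z}\alpha_qI_q(\kappa r)^2 .
\]
For $q\geq0$ let
\[
P_q(r)=\frac{I_q(\kappa r)I_{q+1}(\kappa r)}{I_q(\kappa)I_{q+1}(\kappa)},\qquad\beta_q=\frac{q}{q+\delta_q(\kappa)} .
\]
With all functions evaluated at $\kappa$, the Wronskian identities read
\[
\alpha_q=\frac{1}{(q+\delta_q)I_q^2}-\frac{K_q}{I_q},\qquad\kappa(I_qK_{q+1}+I_{q+1}K_q)=1 .
\]
They imply $\kappa(\alpha_q+\alpha_{q+1})I_qI_{q+1}=1+\beta_{q+1}-\beta_q$. Using $2I_q'=I_{q-1}+I_{q+1}$, we find
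\[
S_t'(r)=r+\sum_{q\geq0}r^{2q+1}-\sum_{q\geq0}(1+\beta_{q+1}-\beta_q)P_q(r).
\]
The $\beta_q$ increase from $0$ to $1$. Also $P_q\leq P_0$, because each ratio $I_{q+1}/I_q$ is an increasing function. Therefore
\begin{equation}\label{eq:Sprime}
S_t'(r)\geq2\big(r-P_0(r)\big)+\sum_{q\geq1}\big(r^{2q+1}-P_q(r)\big).
\end{equation}

\smallskip\emph{Step 2 --- Integrating in $r$.} Integration by parts shows
\[
\Gain(t)=\sum_np_n\int_0^1S_t'(r)(r^2-r^{2n+2})\,dr .
\]
Fix $q$, put $k=q+2$, and write $P_q(r)=r^{2q+1}F(r^2)$. The function $F$ is increasing, with $F(1)=1$. Chebyshev's integral inequality gives
\begin{equation}\label{eq:cheb}
\int_0^1(r^{2q+1}-P_q)(r^2-r^{2n+2})\,dr\geq\tfrac12\gamma_n(k)(1-\overline F),\qquad\overline F:=k\int_0^1x^{k-1}F\,dx .
\end{equation}

When $q=0$, the identity $(x^2I_1^2)'=2x^2I_0I_1$ yields
\[
\overline F=\frac{2\delta_0(\kappa)}{t}=\frac{2}{2+\delta_1(\kappa)}\leq\frac{2}{\sqrt{t+4}} .
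\]
When $q\geq1$, let $b=\sqrt{t+(k+1)^2}-(k+1)$. Since $\delta_q(x)/x^2$ decreases,
\[
\frac{F'(x)}{F(x)}=\frac{(\delta_q+\delta_{q+1})(\kappa\sqrt x)}{2x}\geq\frac{(\delta_q+\delta_{q+1})(\kappa)}{2}\geq b .
\]
So by Chebyshev's inequality again,
\[
1-\overline F=\int_0^1x^kF'\,dx\geq b\int_0^1x^kF\,dx\geq\frac{b\,\overline F}{k+1}.
\]
In both cases we have shown $\overline F\leq K/\sqrt{t+K^2}$, where $K=2$ if $k=2$ and $K=k+1$ if $k\geq3$.

\smallskip\emph{Step 3 --- Integrating in $t$.} One has
\[
1-\frac{K}{\sqrt{t+K^2}}=\frac1\pi\int_0^\pi\omega_t(K^2/\sin^2\phi)\,d\phi .
\]
By \eqref{eq:mellin}, the $\nu$-integral of this expression is $\pi^{-1}\int_0^\pi(K^{-1}\sin\phi)^{2\e}d\phi$. That is at least $(2K)^{-2\e}$, since the geometric mean of $\sin\phi$ is $1/2$. Combine with \eqref{eq:Sprime} and \eqref{eq:cheb}.
\end{proof}

\section{\bf Proof of Theorem \ref{th:A}, concluded --- comparing the coefficients}

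Integrate Lemma \ref{le:schur} against $\nu$, and insert \eqref{eq:trace}, \eqref{eq:mellin} and Lemmas \ref{le:loss} and \ref{le:gain}. The bound on the loss has finite integral because $|c_q|\leq1$, and the other series have nonnegative terms. After multiplying by $8^\e$ we obtain
\[
\frac{8^\e}{s}\big(\zeta_\Omega(s)-\zeta_\D(s)\big)\geq\frac12\sum_np_n\sum_{k\geq2}w_k\gamma_n(k)-\sum_{q\geq2}\ell_q|c_q|^2,
\]
where
\begin{align*}
w_2&=2^{1-\e}-1, & w_k&=\big((k+1)^2/2\big)^{-\e}\quad(k\geq3),\\
\ell_2&=\tfrac12(1-\e4^\e), & \ell_q&=4^\e(2q^{-2\e}-1)/q\quad(q\geq3).
\end{align*}
For even $q$ let $L_q=\max(\ell_q,\ell_{q+1},0)$. By Lemma \ref{le:pair}, the right side is at least $\frac12\sum_{n\geq1}p_n\Theta_n$, where
\[
\Theta_n=\sum_{k\geq2}w_k\gamma_n(k)-2\sum_{q=2,4,\dots}L_q\Big(1-\frac{q}{n+1}\Big)_{\!+}.
\]
We will show $\Theta_n>0$ for every $n\geq1$. This proves the inequality in Theorem \ref{th:A}. It also shows that equality forces $\varphi$ to be constant, so that $\Omega$ is a disk.

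All the $w_k$ are positive. If $\e\geq1/2$ then every $L_q$ vanishes, and we are done. So assume $\e<1/2$. From $2x-1\leq x^2$ we get
\begin{equation}\label{eq:ell}
\ell_q\leq(q^4/4)^{-\e}/q,\qquad q\geq3 .
\end{equation}

\subsection*{The terms $2\leq k\leq5$ outweigh the term $q=2$}
The function $\log(1-\e4^\e)$ is concave on $[0,1/2)$, and its tangent line at $\e=1/5$ is $0.151\ldots-(2.289\ldots)\e$. Together with \eqref{eq:ell} for $q=3$, this gives
\[
2L_2\leq1.17\,e^{-2.2\e}.
\]
Next, $w_2\geq6^{-\e}$, because $\log w_2$ is concave in $\e$ and the inequality holds at $\e=0$ and $1/2$. Thus $w_2,\dots,w_5$ are at least the $(-\e)$-th powers of $6,\ 8,\ 12.5,\ 18$.

The logarithms of these four numbers have average $2.18\ldots$ with respect to the weights $1/k$. Their average with respect to the weights $\gamma_n(k)$ is smaller, since $k\gamma_n(k)$ decreases with $k$. Applying Jensen's inequality twice, with $\sum_{k=2}^51/k=77/60$, we get
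\[
\sum_{k=2}^5w_k\gamma_n(k)\geq e^{-2.2\e}\sum_{k=2}^5\frac1k\,\frac{n}{n+k}\geq e^{-2.2\e}\,\frac{1.28\,n}{n+3.12}.
\]
This strictly exceeds $2L_2(n-1)/(n+1)$, because
\[
1.28n(n+1)-1.17(n-1)(n+3.12)=0.11n^2-1.2004n+3.6504
\]
has negative discriminant.

\subsection*{The terms $k\geq6$ outweigh the terms $q\geq4$}
By \eqref{eq:ell} it remains to prove
\[
\sum_{k\geq6}\Big(\frac{(k+1)^2}{2}\Big)^{-\e}\gamma_n(k)\geq\sum_{\substack{4\leq q\leq n\\ q\text{ even}}}\Big(\frac{q^4}{4}\Big)^{-\e}\Big(\frac2q-\frac2{n+1}\Big).
\]
Insert $x^{-\e}=\int_x^\infty\e y^{-1-\e}\,dy$ on both sides. It then suffices to show, for each even $Q$ with $4\leq Q\leq n$, that
\begin{equation}\label{eq:cum}
\sum_{k=6}^{P-1}\gamma_n(k)\geq\sum_{q=4,6,\dots,Q}\Big(\frac2q-\frac2{n+1}\Big),\qquad P:=\lfloor Q^2/\sqrt2\rfloor .
\end{equation}

If $Q=4$ then $P=11$, and by convexity the left side is at least $5\gamma_n(8)$. The inequality $5\gamma_n(8)\geq\frac12-\frac2{n+1}$ is equivalent to $n^2-15n+96\geq0$, which always holds.

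If $Q\geq6$ then $P\geq2Q^2/3\geq4Q$. The left side of \eqref{eq:cum} is at least
\[
\int_6^P\gamma_n(k)\,dk=\log\frac{P(n+6)}{6(n+P)},
\]
while by convexity of $1/q$ the right side is at most
\[
\log\frac{Q+1}{3}-\frac{Q-2}{n+1}\leq\log\frac{(Q+1)(n+1)}{3(n+Q-1)} .
\]
So we need
\[
P(n+6)(n+Q-1)-2(Q+1)(n+1)(n+P)\geq0,\qquad n\geq Q .
\]
This quadratic in $n$ has leading coefficient $P-2Q-2>0$. At $n=Q$ its derivative is $P(Q+3)-2(Q+1)(2Q+1)>0$, and its value is
\[
P(7Q-8)-2Q(Q+1)^2\geq\tfrac23Q(4Q^2-14Q-3)>0 .
\]
Hence \eqref{eq:cum} holds, and Theorem \ref{th:A} is proved. \qed

\appendix
\section{Facts about Bessel functions}

Throughout the paper, $j_{q,l}$ and $j'_{q,l}$ denote the positive zeros of $J_q$ and $J_q'$, and $I_q,K_q$ are the modified Bessel functions \cite{W44}. We have used the tabulated values $j_{0,1}=2.404\ldots$, $j_{1,1}=3.831\ldots$, $j'_{1,1}=1.84118\ldots$, $j'_{1,2}=5.331\ldots$, $j'_{2,1}=3.054\ldots$ and $J_1(j'_{1,1})=0.58186\ldots$.

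\begin{lemma}\label{le:J}
Let $u(r)e^{i\theta}$ be the first excited state of the disk, normalized in $L^2(m)$, and let $\eta=r^2/u^2$. Then $\eta(0)<0.96/\lambda$, and for $0<r\leq1$,
\[
\eta(0)\leq\eta(r)\leq\eta(0)(1+1.51r^2),\qquad2(ru'/u)^2\geq2-\lambda r^2 .
\]
\end{lemma}

\begin{proof}
With $x=\lambda r^2$ we have $u=u'(0)\,r\prod_l(1-x/j_{1,l}^2)$. Thus $\eta$ is an increasing, convex function of $r^2$. Further,
\[
\frac{\eta(1)}{\eta(0)}=\frac{\lambda}{4J_1(\sqrt\lambda)^2}=2.503\ldots,
\]
and the normalization gives $\eta(1)=1-1/\lambda$. The claims about $\eta$ follow.

The last claim is trivial when $x\geq2$. When $x<2$, use $\sum_lj_{1,l}^{-2}=1/8$ and $j_{1,l}^2>14$ to get
\[
\frac{ru'}{u}=1-\sum_l\frac{2x}{j_{1,l}^2-x}\geq1-\frac x4-\frac{x^2}{32}\geq\sqrt{1-x/2}. \qedhere
\]
\end{proof}

\begin{lemma}\label{le:I}
Let $\delta_q(x)=xI_{q+1}(x)/I_q(x)$, for $q\geq0$ and $x>0$. Then
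\[
xI_q'/I_q=q+\delta_q,\qquad\delta_q\,(2q+2+\delta_{q+1})=x^2 .
\]
The ratio $I_{q+1}/I_q$ increases with $x$ and decreases with $q$. The function $\delta_q(x)/x^2$ is decreasing, and $\delta_q(x)\geq\sqrt{x^2+c^2}-c$ whenever $c\geq q+1$.
\end{lemma}

\begin{proof}
The identities are the standard recurrences, and the monotonicity properties of the ratio are in \cite{A74}. Hence $\delta_q/x^2=1/(2q+2+\delta_{q+1})$ decreases. Also $x^2\leq\delta_q(2c+\delta_q)$, which gives the lower bound.
\end{proof}

\end{document}
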